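\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newenvironment{proofof}[1]{\begin{trivlist}\item {\it Proof #1:~~}}{\qed\end{trivlist}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\newcommand\R{\mathbf{R}}
\newcommand\E{\mathbf{E}}
\newcommand\Prob{\mathbf{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\Nm{\mathrm{N}}
\newcommand\pp{\mathfrak{p}}
\newcommand\ia{\mathfrak{a}}
\newcommand\Sing{\mathfrak{S}}
\newcommand\TT{\mathcal{T}}
\newcommand\cS{\mathcal{S}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\vQ{\vec{Q}}
\newcommand\ww{\mathbf{w}}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\mathrm{Tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

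\title[Hypothesis H for polynomial configurations]{Hypothesis H for polynomial configurations in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schinzel's Hypothesis H predicts that the polynomials $x+P_1(y),\dots,x+P_k(y)$ are simultaneously prime infinitely often unless there is a local obstruction. Over $\Z$, Tao and Ziegler proved this when the $P_i$ vanish at $0$, and when all the differences $P_i-P_j$ have the same positive degree. In the first case L\^e and Wolf showed that $y$ can be a shifted prime. We prove the prediction for all $P_i$ with non-constant differences, of arbitrary degrees and with arbitrary constant terms, in every number field whose degree is large in terms of $k$ alone. The step may be required to be a prime or a shifted prime. In suitable regions the number of configurations agrees with the Bateman--Horn conjecture up to a relative error that tends to $0$ as the degree of the field grows.
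\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Soon after Green and Tao \cite{gt} found long arithmetic progressions in the primes, Tao and Ziegler \cite{tz1} carried the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{bl} over to the primes. L\^e and Wolf \cite{lw} then restricted the step.

\begin{theorem}[Tao--Ziegler, L\^e--Wolf]\label{thm:lw}
If $P_1,\dots,P_k\in\Z[y]$ vanish at $0$, then $x+P_1(y),\dots,x+P_k(y)$ are all prime for infinitely many pairs of positive integers $x,y$. One may also require $y+1$ to be prime.
\end{theorem}

This is a recurrence theorem. It holds in every relatively dense subset of the primes, and for that reason its proof cannot handle general constant terms or give an asymptotic formula. Schinzel's Hypothesis H and the Bateman--Horn conjecture predict much more. For linear $P_i$ with distinct slopes these predictions were confirmed by Green, Tao and Ziegler \cite{gtlin,gtz}. In higher degree the main result is the following one from \cite{tz3}, which was made quantitative in \cite{mtw}.

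\begin{theorem}[Tao--Ziegler]\label{thm:tz}
Let $P_1,\dots,P_k\in\Z[y]$ have degree at most $d\geq1$, and suppose that $P_i-P_j$ has degree exactly $d$ for $i\neq j$. If $\prod_i(x+P_i(y))$ has no fixed prime divisor, then its factors are simultaneously prime infinitely often, with the frequency predicted by Bateman and Horn.
\end{theorem}

Tao and Ziegler point out that it should be enough for the differences $P_i-P_j$ to be non-constant, and they identify the missing ingredient. If one difference is linear and another has degree $d$, one needs Gowers uniformity of the primes up to $X$ in almost all intervals of length $X^{1/d}$. To our knowledge this is available only for length $X^{1/3+\eps}$ \cite{mrstt}. For example, we know of no proof that
\begin{equation}\label{eq:example}
x,\qquad x+y,\qquad x+2y+2,\qquad x+y^{100}
\end{equation}
are simultaneously prime for infinitely many integers $x,y$.

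The same questions arise in the ring of integers $\OO$ of a number field $K$, where an element is called \emph{prime} if it generates a non-zero prime ideal. The recurrence theorem for linear patterns is due to Kai, Mimura, Munemasa, Seki and Yoshino \cite{kmmsy}. Kai \cite{kai} then settled the linear case with general constant terms.

\begin{theorem}[Kai]\label{thm:kailin}
Let $\psi_1,\dots,\psi_k$ be polynomials of degree $1$ over $\OO$ whose linear parts are pairwise independent over $K$. If no prime ideal divides all values of their product, then they are simultaneously prime infinitely often, with the expected frequency.
\end{theorem}

In this paper we treat polynomials of all degrees, provided that $K$ has large degree. Consider a system
\[F_i(x,y)=a_ix+P_i(y),\qquad a_i\in\OO\setminus\{0\},\quad P_i\in\OO[y],\qquad i=1,\dots,k.\]
We call it \emph{non-degenerate} if $a_jP_i-a_iP_j$ is non-constant for all $i\neq j$. This only excludes systems that contain a problem of twin prime type.

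\begin{theorem}\label{thm:main}
For each $k\geq2$ there is an $n_0(k)$ with the following property. Let $K$ be any number field of degree at least $n_0(k)$, and let $F_1,\dots,F_k$ be a non-degenerate system over $\OO$. If no prime ideal divides all values of $F_1\cdots F_k$ on $\OO^2$, then the pairs $(x,y)\in\OO^2$ for which every $F_i(x,y)$ is prime are Zariski dense in the plane. If no prime ideal divides all values of $yF_1\cdots F_k$, the same holds with $y$ prime as well.
\end{theorem}

The threshold does not depend on the degrees or coefficients of the polynomials, or on the discriminant of $K$. Our proof gives $n_0(k)=\exp(O(k8^k))$. Thus \eqref{eq:example} takes prime values in every field of degree at least $n_0(4)$, and so does every other non-degenerate system of length four without a local obstruction. Since the constant terms are arbitrary, the last assertion of the theorem also covers steps that are a prime plus any fixed element of $\OO$.

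We can also count configurations. Write $n=[K:\Q]$, fix a $\Z$-basis of $\OO$, and let $[X]$ be the set of elements whose coordinates are at most $X$ in absolute value. Let $\kappa$ be the residue of $\zeta_K$ at $1$, and let $\Nm$ be the absolute norm. Put $\Lambda(\alpha)=\kappa\log\Nm\alpha$ if $\alpha$ is prime, and $\Lambda(\alpha)=0$ otherwise. Take $\iota=1$ if the step is to be prime, and $\iota=0$ if not. The singular series is
\[\Sing=\prod_\pp\beta_\pp,\qquad \beta_\pp=\E_{x,y\in\OO/\pp}\Lambda_\pp(y)^\iota\prod_{i=1}^k\Lambda_\pp(F_i(x,y)),\qquad \Lambda_\pp(\alpha)=\frac{\Nm\pp}{\Nm\pp-1}1_{\pp\nmid\alpha}.\]
Non-degeneracy gives $\beta_\pp=1+O(\Nm\pp^{-2})$, so $\Sing>0$ exactly when there is no local obstruction.

Let $d\geq2$ be an upper bound for the degrees of the $P_i$. For a unit $z\in\OO^\times$ put
\[S(z;N,A)=\E_{x\in z^{-d}[AN^d]}\ \E_{y\in z^{-1}[N]}\ \Lambda(y)^\iota\prod_{i=1}^k\Lambda(F_i(x,y)).\]
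Here $x$ and $y$ have their natural relative sizes, as in \cite{tz3}. The unit $z$ specifies how these sizes are shared among the infinite places of $K$.

\begin{theorem}\label{thm:count}
Let $n\geq4$, let $F_1,\dots,F_k$ be non-degenerate, and suppose that $\Sing>0$. For every sufficiently large $A$ there are arbitrarily large $N$, and units $z$ whose conjugates are at most $3N$ in absolute value, such that
\[S(z;N,A)=\left(1+O_k\big(n^{-1/2^{k-1}}\big)\right)\Sing.\]
The implied constant depends only on $k$.
\end{theorem}

In fact the estimate holds on average over an explicit family of shapes (Theorem \ref{thm:avg} below). We do not prove anything new for $K=\Q$, and for a fixed field the relative error above does not tend to zero.

The idea is to avoid estimates for primes in short intervals. Multiplication by units preserves primality, so the counts for different $z$ can all be written in terms of one function on one box. An error in the count for a given $z$ forces this function to have local structure in a direction determined by $z$. Using the Subspace Theorem and the concatenation theorem of Tao and Ziegler \cite{tz2}, we show that structure shared by $d+1$ directions is global, and Kai's work rules out global structure. There are $\gg dn$ directions, and a sieve bounds the total amount of structure in terms of $k$. Hence most directions carry very little of it. To keep the sieve bound independent of $d$, we combine the densification method of Conlon, Fox and Zhao \cite{cfz} with a Cauchy--Schwarz argument whose length depends only on $k$. Prime steps are handled by the method of Frantzikinakis, Host and Kra \cite{fhk}, as they are in \cite{lw}.

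Section \ref{sec:prelim} fixes the units and the notation. In Section \ref{sec:overview} we state five propositions and deduce our theorems from them. Section \ref{sec:toy} works through a two-term example. The transference argument is in Section \ref{sec:forms}, the comparison of different directions is in Section \ref{sec:bessel}, and the PET induction is in Section \ref{sec:pet}. After some remarks in Section \ref{sec:remarks}, an appendix contains the sieve computations.

\section{Preliminaries}\label{sec:prelim}

The field and the system are fixed from now on, with $n\geq4$. Implied constants may depend on them, and on any other fixed parameter. The three constants
\[J=2^{4^k},\qquad B=17(k+1)J,\qquad C_k=2^{k+2}B^{2k}\]
depend only on $k$. The letter $v$ denotes an infinite place, $|\cdot|_v$ is the usual absolute value of the corresponding embedding, and $n_v\in\{1,2\}$ is the local degree. A \emph{box} is a product of intervals in our basis, and $\phi$ is the Euler function of $\OO$.

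\subsection*{The units}
There are $r\geq n/2$ infinite places. Put $\rho=\lfloor r/2\rfloor\geq n/6$, and choose $\rho$ disjoint pairs of places $(v_g,v_g')$. A \emph{direction} is an element of
\[\TT=\{(g,j):1\leq g\leq\rho,\ 0\leq j\leq d-1\}.\]
For $\tau=(g,j)$ let $\sigma_v(\tau)$ equal $j$ if $v=v_g$, equal $d-1-j$ if $v=v_g'$, and equal $0$ otherwise. Put
\[e_v(\tau)=1-\frac{n\sigma_v(\tau)}{n_v(d-1)},\qquad\text{so that}\qquad\sum_vn_ve_v(\tau)=0.\]
For each positive integer $q$, the logarithms of the units congruent to $1$ modulo $q$ form a full lattice in the hyperplane $\sum_vn_vx_v=0$. By simultaneous approximation there are arbitrarily large $t$ for which all the vectors $(te_v(\tau))_v$ lie within distance $1$ of this lattice. Taking $q=1!,2!,\dots$ and $N=e^t$, we obtain a sequence $\mathcal N$ of reals tending to infinity, and units $z_\tau=z_\tau(N)$ for $N\in\mathcal N$, such that
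\begin{equation}\label{eq:units}
\tfrac13N^{e_v(\tau)}\leq|z_\tau|_v\leq3N^{e_v(\tau)}\leq 3N,
\end{equation}
and such that $z_\tau\equiv1\pmod q$ for each fixed $q$ once $N$ is large.

\begin{theorem}\label{thm:avg}
For any such sequence of units,
\[\limsup_{A\to\infty}\ \limsup_{N\in\mathcal N}\ \E_{\tau\in\TT}\left|S(z_\tau;N,A)-\Sing\right|\leq C_k\rho^{-1/2^{k-1}}\Sing.\]
\end{theorem}

Put $W=\Nm(a_1\cdots a_k)\prod_{p\leq w}p$. We choose a sequence of triples $(A,w,N)$, with all three entries tending to infinity, along which the average in Theorem \ref{thm:avg} tends to the double limit superior, and for which
\[A\leq W\leq\log\log N,\qquad z_\tau\equiv1\pmod{W^2}.\]
We also fix a non-principal ultrafilter on this sequence. All objects may depend on $N$ unless they are called fixed. Limits and the notation $o(1)$ refer to the ultrafilter, and statements need only hold on a set of $N$ belonging to it.

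A real number, or an element of $\OO$, is \emph{moderate} if its absolute values are at most $W^{O(1)}$. By the product formula, a non-zero moderate $q\in\OO$ has $|q|_v\geq W^{-O(1)}$ for every $v$.

\subsection*{The $W$-trick and the majorant}
Since $\Lambda$ is invariant under units,
\begin{equation}\label{eq:rescale}
S(z;N,A)=\E_{x\in[AN^d]}\E_{y\in[N]}\Lambda(y)^\iota\prod_i\Lambda\big(a_ix+z^dP_i(y/z)\big).
\end{equation}
Call a pair of classes $x_0\bmod W$, $y_0\bmod W^2$ \emph{reduced} if $y_0^\iota$ and all the elements $b_i=F_i(x_0,y_0)$ are coprime to $W$. We take moderate representatives. Given such a pair, put $L=\lfloor AN^d/W\rfloor$, $M=\lfloor N/W^2\rfloor$ and
\[\Lambda_i(x)=\frac{\phi(W)}{W^n}\Lambda(a_iWx+b_i),\qquad\varpi(y)=\left(\frac{\phi(W)}{W^n}\Lambda(W^2y+y_0)\right)^\iota,\]
\[R_i^\tau(y)=\frac{z_\tau^dP_i\big((W^2y+y_0)/z_\tau\big)-P_i(y_0)}{a_iW}.\]
As $z_\tau\equiv1\pmod{W^2}$ and $a_i\mid W$, we have $R_i^\tau\in\OO[y]$. By \eqref{eq:units}, $R_i^\tau$ maps $[M]$ into $[O(L/A)]$. Note that the functions $\Lambda_i$ and $\varpi$ do not depend on $\tau$.

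Fix a smooth even function $\chi$ supported on $[-1,1]$ with $\chi(0)\geq1/2$ and $\int_0^1\chi'(t)^2dt=1$. Put $R=L^{n/(4J)}$ and
\[\theta(\alpha)=\frac{\phi(W)}{W^n}\,\kappa\log R\,\Bigg(\sum_{\ia\mid\alpha}\mu(\ia)\chi\left(\frac{\log\Nm\ia}{\log R}\right)\Bigg)^2,\qquad\nu_i(x)=\theta(a_iWx+b_i).\]
An ideal has $O(\log^{r-1}N)$ generators in $[N^{O(1)}]$. So the $x\in[2L]$ for which $a_iWx+b_i$ has norm at most $R$ make up a proportion $O(N^{-c})$ for some $c>0$. Such sets are negligible in all our averages, and we redefine $\Lambda_i$ to be $0$ at these $x$. Then
\[0\leq\Lambda_i\leq17J\nu_i\quad\text{on }[2L].\]

Let $G=\OO/(2L+1)\OO$. We regard functions on $\OO$ as functions on $G$ by using the representatives in $[L]$, and we write $\int_G$ for the average over $G$. Put
\[f_i=\Lambda_i-1,\qquad\nu=\frac{1+\nu_1+\dots+\nu_k}{k+1}.\]
A function $g:G\to\R$ is \emph{dominated} if $|g|\leq B\nu$. Each $f_i$ is dominated, and so is every function bounded by $1$.

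\subsection*{Box norms and factors}
Progressions and their sums are always counted with multiplicity. For a list $\vQ=(Q_1,\dots,Q_s)$ of generalized arithmetic progressions, the Gowers box norm and the dual operator are given by
\[\|g\|_{\vQ}^{2^s}=\E_{h_j\in Q_j-Q_j}\int_G\prod_{\omega\in\{0,1\}^s}g(x+\omega\cdot h),\qquad\cD_{\vQ}(g_\omega)(x)=\E_{h_j\in Q_j-Q_j}\prod_{\omega\neq0}g_\omega(x+\omega\cdot h).\]
We write $\cD_{\vQ}g$ when all $g_\omega$ equal $g$, so that $\int_Gg\,\cD_{\vQ}g=\|g\|_{\vQ}^{2^s}$. Lists always have fixed length.

A \emph{$\vQ$-dual} is a convex combination, of any length, of functions $\cD_{\vQ}(g_\omega)$ with real $|g_\omega|\leq1$. Translates and averages of $\vQ$-duals are $\vQ$-duals. The product of a $\vQ$-dual and a $\vQ'$-dual is a dual for the concatenated list, as one sees by placing the function $1$ at the remaining vertices. The Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{gtlin} gives
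\begin{equation}\label{eq:gcs}
\Big|\int_Gg\Psi\Big|\leq\|g\|_{\vQ}\qquad\text{for every $g$ and every $\vQ$-dual $\Psi$.}
\end{equation}

A function on $G$ is \emph{bounded} if it is bounded uniformly in $N$. Give the bounded functions the inner product $\langle g,g'\rangle=\lim\int_Gg g'$. Modulo null functions they form the space $L^\infty$ of a probability space, the Loeb space of $G$. We write $\|\cdot\|$ for its $L^2$ norm.

Given a family $\cQ$ of progressions, let $\cA(\cQ)$ consist of the fixed finite linear combinations of duals for lists from $\cQ$. Let $Z(\cQ)$ be its closure in $L^2$. As $\cA(\cQ)$ is an algebra containing the constants, the Weierstrass approximation theorem gives two facts. First, $Z(\cQ)$ is the $L^2$ space of a sub-$\sigma$-algebra, so the projection onto it is a conditional expectation. Second, an element of $Z(\cQ)$ that is bounded by $1$ is an $L^2$ limit of elements of $\cA(\cQ)$ that are bounded by $1$ everywhere. Moreover, by \eqref{eq:gcs} and the identity for $\int_Gg\,\cD_{\vQ}g$, a bounded function $g$ satisfies
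\begin{equation}\label{eq:char}
g\perp Z(\cQ)\iff\|g\|_{\vQ}=o(1)\text{ for all lists $\vQ$ from $\cQ$.}
\end{equation}

We use the following families. In them, $q\in\OO\setminus\{0\}$ and $H\geq1$ are moderate.
\begin{itemize}
\item For $\tau\in\TT$, the family $\cQ_\tau$ consists of the progressions $qz_\tau^{d-1}[N/H]$.
\item For non-empty $\cS\subseteq\TT$, the family $\cQ_\cS$ consists of the sums $\sum_{\tau\in\cS}Q_\tau$ with $Q_\tau\in\cQ_\tau$.
\item The family $\cQ_0$ consists of the progressions $q[N^d/H]$ that lie in $[L]$.
\end{itemize}
The corresponding spaces are $Z_\tau,Z_\cS,Z_0$, with orthogonal projections $\Pi_\tau,\Pi_\cS,\Pi_0$. We put $\cA_0=\cA(\cQ_0)$. We think of $Z_\tau$ as local structure in the direction $\tau$, and of $Z_0$ as global structure.

\section{Overview of the proof}\label{sec:overview}

We use three results as black boxes. The first is \cite[Theorem 2.2]{kai}. Let $\mathcal P$ be the product of the rational primes below $\exp(\log^{1/10}N)$, and put $\Lambda^\sharp(\alpha)=\mathcal P^n\phi(\mathcal P)^{-1}1_{(\alpha,\mathcal P)=1}$. Kai's von Mangoldt function includes prime powers, which make no difference here.

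\begin{theorem}[Kai]\label{thm:kai}
For fixed $s$ and $C$, and for $N\leq X\leq N^{O(1)}$, the Gowers norm of $\Lambda-\Lambda^\sharp$ on $[X]$ satisfies $\|\Lambda-\Lambda^\sharp\|_{U^s([X])}\ll\log^{-C}N$.
\end{theorem}

The second is a case of \cite[Theorem 1.13]{tz2}. We write $\eps\vQ$ for the list obtained by multiplying all side lengths by $\eps$, and $\vQ+\vQ'$ for the list of all sums $Q_i+Q_j'$. Box norms of complex functions carry the usual conjugations.

\begin{theorem}[Tao--Ziegler]\label{thm:concat}
Let $\vQ,\vQ'$ be lists of at most $m$ symmetric progressions of rank at most $m$ in $G$, and let $|f|\leq1$. Let $c_1(\eps)\to0$ as $\eps\to0$. Suppose that for all $\eps>0$ we have $|\int_Gfg|\leq c_1(\eps)$ whenever $|g|\leq1$ and $\min(\|g\|_{\eps\vQ},\|g\|_{\eps\vQ'})\leq\eps$. Then $|\int_Gfg|\leq c_2(\eps)$ whenever $|g|\leq1$ and $\|g\|_{\eps(\vQ+\vQ')}\leq\eps$. Here $c_2$ depends only on $m$ and $c_1$, and $c_2(\eps)\to0$ as $\eps\to0$.
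\end{theorem}

The third is the Subspace Theorem; see \cite[\S7.2]{bg}.

\begin{theorem}[Schmidt]\label{thm:subspace}
For each infinite place $v$, let $\ell_{v,1},\dots,\ell_{v,a}$ be linearly independent linear forms on $K^a$, and let $\eps>0$. The non-zero $u\in\OO^a$ satisfying
\[\prod_v\prod_{j=1}^a|\ell_{v,j}(u)|_v^{n_v}<\Big(\max_{v,j}|u_j|_v\Big)^{-\eps}\]
lie in finitely many proper subspaces of $K^a$.
\end{theorem}

We now state our propositions. The first two are sieve estimates, proved in the appendix.

\begin{definition}\label{def:spread}
A random element $t$ of $[N^{O(1)}]$ is \emph{spread} if there is a non-zero moderate $q\in\OO$ such that, uniformly in $c\in\OO$,
\begin{itemize}
\item $\Prob(t=c)\leq N^{-1/2}$;
\item $\Prob(t\equiv c\bmod\pp)\ll1/\Nm\pp$ for all $\pp\nmid qW$ with $\Nm\pp\leq\log N$.
\end{itemize}
\end{definition}

A spread element stays spread when it is multiplied by a non-zero moderate element, or when an independent random element of $[N^{O(1)}]$ is added to it. Put $\theta^\sharp=\phi(W)W^{-n}\Lambda^\sharp$.

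\begin{proposition}[Correlation estimate]\label{prop:corr}
Let $X=L$ and $j\leq J$. Let $c_1,\dots,c_j\in\{a_1,\dots,a_k,W\}$. Let $\gamma_1,\dots,\gamma_j$ be random elements of $[N^{O(1)}]$, coprime to $W$, such that $c_{l'}\gamma_l-c_l\gamma_{l'}$ is spread for $l\neq l'$. Let $\Omega\subseteq[O(X)]$ be a box, which may also be random. Then
\[\E\,\Big|X^{-n}\sum_{x\in\Omega}\Big(\prod_{l=1}^j\theta(c_lWx+\gamma_l)-1\Big)\Big|=o(1).\]
With $\theta^\sharp$ in place of $\theta$, the same holds for every fixed $j$ and for $X\in\{L,M\}$.
\end{proposition}

For a function $a$ supported on $[M]$, put $\|a\|_{U^s}^{2^s}=M^{-n(s+1)}\sum_{y\in\OO,\,h\in\OO^s}\prod_\omega a(y+\omega\cdot h)$.

\begin{proposition}[Global uniformity]\label{prop:global}
We have $\|f_i\|_{\vQ}=o(1)$ for every list $\vQ$ from $\cQ_0$. Also $\|(\varpi-1)1_{[M]}\|_{U^s}=o(1)$ for every fixed $s$.
\end{proposition}

In particular $\varpi$ has mean $1+o(1)$ on $[M]$. From now on $\E_y$ without a range denotes the average over $[M]$ with weight proportional to $\varpi$. Define
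\[T_\tau(g_1,\dots,g_k)=\E_y\int_G\prod_{i=1}^kg_i\big(x+R_i^\tau(y)\big).\]
An \emph{$(i,\tau)$-adjoint} is a function
\[D(x)=\E_y\prod_{j\neq i}g_j\big(x+R_j^\tau(y)-R_i^\tau(y)\big)\]
in which the $g_j$ are dominated. Thus $T_\tau(g_1,\dots,g_k)=\int_Gg_iD$.

\begin{proposition}[Transference]\label{prop:transfer}
For each $(i,\tau)$-adjoint $D$ there is a function $D^\flat$ with $|D^\flat|\leq B^{k-1}$ and $\int_G(D-D^\flat)^2=o(1)$. If $\Phi=\sum_lc_lD_l$ is a fixed finite linear combination of adjoints, possibly for different directions, and $g$ is dominated, then
\[\lim\Big|\int_Gg\Phi\Big|\leq B\,\Big\|\sum_lc_lD_l^\flat\Big\|.\]
\end{proposition}

\begin{proposition}[Bessel inequality]\label{prop:bessel}
If $\varphi\in L^2$ is orthogonal to $Z_0$, then
\[\E_{\tau\in\TT}\|\Pi_\tau\varphi\|^2\leq\rho^{-1}\|\varphi\|^2.\]
\end{proposition}

\begin{proposition}[Local structure]\label{prop:local}
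If $D$ is an $(i,\tau)$-adjoint, then $D^\flat\in Z_\tau$.
\end{proposition}

The constants in Propositions \ref{prop:transfer} and \ref{prop:bessel} involve only $k$ and $\rho$. The degree $d$ and the finer arithmetic of $K$ affect only rates of convergence.

\begin{proofof}{of Theorem \ref{thm:avg} assuming Propositions \ref{prop:corr}--\ref{prop:local}}
We first show that for any choice of reduced classes,
\begin{equation}\label{eq:goal}
\lim\E_\tau\left|T_\tau(\Lambda_1,\dots,\Lambda_k)-1\right|\leq C_k\rho^{-1/2^{k-1}}.
\end{equation}
For non-empty $I\subseteq\{1,\dots,k\}$, let $\delta_I(\tau)$ be the supremum of $\lim|T_\tau(g_1,\dots,g_k)|$, where $g_i=f_i$ for $i\in I$, and the other $g_j$ range over elements of $\cA_0$ bounded by $1$. It is finite by Proposition \ref{prop:transfer}. Put $\delta_I=\E_\tau\delta_I(\tau)$.

If $I=\{i\}$, the adjoint formed from the other $g_j$ lies in $\cA_0$. So $\delta_I=0$ by \eqref{eq:gcs} and Proposition \ref{prop:global}.

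Now let $|I|\geq2$ and fix $i\in I$. For each $\tau$ choose functions that attain $\delta_I(\tau)$ to within $\eps$. Let $D_\tau$ be the corresponding $(i,\tau)$-adjoint, with its sign chosen so that $\lim\int_Gf_iD_\tau\geq0$. Put $\Phi=\E_\tau D_\tau^\flat$ and $\varphi=\Phi-\Pi_0\Phi$. Proposition \ref{prop:transfer} gives
\[\delta_I-\eps\leq B\|\Phi\|\leq B\,\E_\tau\|\Pi_0D_\tau^\flat\|+B\|\varphi\|.\]
The function $\Pi_0D_\tau^\flat$ is an $L^2$ limit of functions $B^{k-1}\Psi$ with $\Psi\in\cA_0$ and $|\Psi|\leq1$. For such $\Psi$ we have $|\langle D_\tau^\flat,\Psi\rangle|\leq\delta_{I\setminus\{i\}}(\tau)$. Hence
\[\|\Pi_0D_\tau^\flat\|^2=\langle D_\tau^\flat,\Pi_0D_\tau^\flat\rangle\leq B^{k-1}\delta_{I\setminus\{i\}}(\tau).\]
On the other hand, Propositions \ref{prop:local} and \ref{prop:bessel} give
\[\|\varphi\|^2=\E_\tau\langle D_\tau^\flat,\varphi\rangle=\E_\tau\langle D_\tau^\flat,\Pi_\tau\varphi\rangle\leq B^{k-1}\rho^{-1/2}\|\varphi\|.\]
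Letting $\eps\to0$, we obtain
\[\delta_I\leq B^k\big(\delta_{I\setminus\{i\}}^{1/2}+\rho^{-1/2}\big).\]
By induction $\delta_I\leq4B^{2k}\rho^{-1/2^{|I|-1}}$. Expanding $\Lambda_i=1+f_i$ now proves \eqref{eq:goal}.

It remains to undo the $W$-trick. Split \eqref{eq:rescale} into classes $x_0\bmod W$ and $y_0\bmod W^2$. A non-reduced pair contributes only when one of the primes involved divides $W$, and these terms are negligible. So
\[S(z_\tau;N,A)=\E_{x_0,y_0}\,\eta(x_0,y_0)\ \E_{x\in[L]}\E_{y\in[M]}\varpi(y)\prod_i\Lambda_i\big(x+R_i^\tau(y)\big)+o(1),\]
where $\eta(x_0,y_0)=\prod_{\pp\mid W}\big(\Lambda_\pp(y_0)^\iota\prod_i\Lambda_\pp(b_i)\big)$. The weight $\eta$ is non-negative, is supported on reduced pairs, and has mean $\Sing+o(1)$.

The inner average differs from $T_\tau(\Lambda_1,\dots,\Lambda_k)$ only through the normalization of $\varpi$ and through wrap-around. Wrap-around affects only those $x$ within distance $O(L/A)$ of the boundary of $[L]$. The differences $R_i^\tau(y)-R_j^\tau(y)$ are spread, by Lemma \ref{lem:spread} below. So by Proposition \ref{prop:corr} these $x$ contribute $O(1/A)+o(1)=o(1)$ to either average. The theorem follows on applying \eqref{eq:goal} to the worst reduced pair for each $N$.
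\end{proofof}

\begin{proofof}{of Theorems \ref{thm:main} and \ref{thm:count}}
Theorem \ref{thm:count} follows from Theorem \ref{thm:avg}, since $\rho\geq n/6$. For Theorem \ref{thm:main}, take $n_0(k)=6(2C_k)^{2^{k-1}}$. Then for some $A$ and infinitely many $N$ there is a $\tau$ with $S(z_\tau;N,A)\geq\Sing/3$. So a proportion $\gg\log^{-k-1}N$ of the pairs in $z_\tau^{-d}[AN^d]\times z_\tau^{-1}[N]$ give prime configurations. A fixed non-zero polynomial vanishes on a proportion $O(N^{-n})$ of this product set. Hence the prime configurations are Zariski dense.
\end{proofof}

\section{A toy example}\label{sec:toy}

This section is only an illustration. Suppose that two polynomials of the system differ by $y$, as the first two in \eqref{eq:example} do. After the rescaling \eqref{eq:rescale} they differ by $z^{d-1}y$. Ignore the other polynomials and the $W$-trick, and take functions $f,g$ bounded by $1$. We are then led to
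\[E_\tau=\E_{y\in[N]}\int_Gf(x)g(x+z_\tau^{d-1}y)=\sum_\xi\widehat f(-\xi)\widehat g(\xi)\widehat{Q_\tau}(\xi),\qquad Q_\tau=z_\tau^{d-1}[N].\]
Here and below, characters of $G$ are written as $x\mapsto e(\Tr(\xi x))$ with $\xi\in K$ and $e(t)=e^{2\pi it}$. For a progression $Q$ we put $\widehat Q(\xi)=\E_{h\in Q}e(\Tr(\xi h))$.

The progression $Q_\tau$ has only about $|G|^{1/d}$ elements, so $\widehat{Q_\tau}$ is large at about $|G|^{1-1/d}$ frequencies. For a single $\tau$, therefore, knowing that each Fourier coefficient of $f$ is $o(1)$ tells us nothing about $E_\tau$. Over $\Z$ this is the short interval problem.

Now let $\tau$ vary. If $\widehat{Q_\tau}(\xi)$ is large, then $\xi$ lies in a long thin box around some point $\lambda_\tau$ of the dual lattice. The shape of this box depends on $\tau$. If this happens for $d+1$ directions, the differences between the $\lambda_\tau$ form a very good simultaneous approximation, and the Subspace Theorem forces them to vanish. Then $\xi$ lies in the intersection of the boxes, which contains only a few frequencies. For every other $\xi$, at most $d$ of the $d\rho$ numbers $\widehat{Q_\tau}(\xi)$ are large. So if the Fourier coefficients of $f$ are $o(1)$, then
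\[\E_\tau|E_\tau|\leq\frac1\rho\sum_\xi|\widehat f(-\xi)||\widehat g(\xi)|+o(1)\leq\frac1\rho+o(1).\]
The degree $d$ has cancelled. This is why each pair of places carries $d$ directions. In general the frequency sets are replaced by the spaces $Z_\tau$. We must also allow unbounded functions, and we deal with this first.

\section{The forms condition and transference}\label{sec:forms}

We shall use the pseudorandomness of $\nu$ in the following form. Suppose that $j\leq J$, and that $t_1,\dots,t_j$ are random elements of $[O(L)]$ whose pairwise differences are spread. Then
\begin{equation}\label{eq:forms}
\E\int_G\prod_{l=1}^j\nu(x+t_l)=1+o(1).
\end{equation}
Indeed, the representative of $x+t_l$ in $[L]$ is $x+t_l+(2L+1)u_l$ for some $u_l\in[O(1)]$. For each of the $O(1)$ choices of $(u_l)$, the corresponding $x$ form a box. Expanding $\nu$ and applying Proposition \ref{prop:corr} on each box gives \eqref{eq:forms}.

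\begin{lemma}\label{lem:spread}
If $y\in[M]$ is chosen with weight proportional to $\varpi$, then $R_i^\tau(y)-R_j^\tau(y)$ is spread for $i\neq j$.
\end{lemma}

\begin{proof}
The polynomial $R_i^\tau-R_j^\tau$ has degree between $1$ and $d$. Its leading coefficient is a unit times a moderate element $q$. So it takes each value at most $d$ times, both in $\OO$ and modulo any $\pp\nmid q$. Each value of $y$ has probability $O(M^{-n}\log N)$. If $\pp\nmid W$ and $\Nm\pp\leq\log N$, each class modulo $\pp$ has probability $O(1/\Nm\pp)$. For $\iota=0$ this is clear. For $\iota=1$ it is the usual sieve bound $O\big(N^n/(\phi(W^2\pp)\log N)\big)$ for the number of primes of $[2N]$ in a class modulo $W^2\pp$.
\end{proof}

The next lemma replaces the weighted PET induction of \cite{tz1,lw}. As in \cite[Section 6]{lw}, we remove all the unknown functions and carry their majorants along. However, we use independent copies of the parameter instead of van der Corput shifts. The number of steps then does not depend on any degree.

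\begin{lemma}\label{lem:cs}
Let $\ell\leq2k-2$. Let $t_0(\zeta),\dots,t_\ell(\zeta)\in[O(L)]$ be functions of a random variable $\zeta$, with spread pairwise differences. If $|g_1|,\dots,|g_\ell|\leq\nu$, then
\[\E_\zeta\int_G(\nu-1)(x+t_0(\zeta))\prod_{c=1}^\ell g_c(x+t_c(\zeta))=o(1).\]
\end{lemma}

\begin{proof}
Let $\zeta_1,\zeta_2,\dots$ be independent copies of $\zeta$. For a word $\ww\in\{0,\dots,\ell\}^p$ put $t_\ww=\sum_{j\leq p}t_{\ww_j}(\zeta_j)$. If $\ww\neq\ww'$, then $t_\ww-t_{\ww'}$ is a spread element plus an independent one, so it is spread. Hence \eqref{eq:forms} applies to any set of at most $J$ words of the same length.

A \emph{diagram} is a set of distinct words of the same length, each labelled with a function $g_\ww\in\{\nu-1,\nu,g_1,\dots,g_\ell\}$. Its \emph{value} is $V=\E\int_G\prod_\ww g_\ww(x+t_\ww)$. We begin with the diagram of one-letter words given by the statement.

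Fix a position $j$ and a letter $c$, and suppose that no word labelled $\nu-1$ has $\ww_j=c$. After we subtract $t_c(\zeta_j)$ from $x$, the factors with $\ww_j=c$ no longer involve $\zeta_j$. Each of them is bounded by $\nu$. By Cauchy--Schwarz and \eqref{eq:forms},
\[V^2\leq(1+o(1))\,\E\int_G\prod_{\ww_j=c}\nu\big(x+t_\ww-t_c(\zeta_j)\big)\Big|\E_{\zeta_j}\prod_{\ww_j\neq c}g_\ww\big(x+t_\ww-t_c(\zeta_j)\big)\Big|^2.\]
Expand the square using copies $\zeta_j,\zeta_j'$, and add $t_c(\zeta_j)+t_c(\zeta_j')$ to $x$. The average on the right becomes the value of a new diagram, in which position $j$ has been split in two:
\begin{itemize}
\item a word with the letter $c$ there becomes one word with $cc$ there, labelled $\nu$;
\item a word with a letter $b\neq c$ there becomes two words, with $bc$ and $cb$ there, and both keep the old label.
\end{itemize}
The new words are distinct. It suffices to show that the new value is $o(1)$.

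We proceed in stages $c=\ell,\ell-1,\dots,1$. At the start of stage $c$ the following will hold.
\begin{itemize}
\item A word labelled $\nu$ has only letters greater than $c$.
\item Every other word has exactly one letter $b\leq c$. Its label is $g_b$ if $b\geq1$, and $\nu-1$ if $b=0$.
\end{itemize}
In stage $c$ we apply the operation with the letter $c$ once at each position that was present at the start of the stage. At a position not yet split, only words labelled $g_c$ contain $c$, so each operation is allowed. Each such word is relabelled $\nu$ when that position is reached. The two conditions then hold with $c-1$ in place of $c$.

Each stage doubles the length of the words, so there are $2^\ell-1$ operations in all. The number of words therefore never exceeds $(\ell+1)2^{2^\ell-1}\leq J$. In the final diagram every label is $\nu$ or $\nu-1$, and $\nu-1$ occurs. Expanding these factors and using \eqref{eq:forms}, we find that the value is $o(1)$.
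\end{proof}

\begin{proofof}{of Proposition \ref{prop:transfer}}
We have $|D|\leq B^{k-1}D_\nu$, where $D_\nu$ is the adjoint in which every function is $\nu$. By \eqref{eq:forms} and Lemma \ref{lem:spread}, $\int_G(D_\nu-1)^2=o(1)$. So we may take $D^\flat$ to be $D$ truncated to the interval $[-B^{k-1},B^{k-1}]$.

The product of two adjoints $D,D'$ is an average over two independent steps $\zeta=(y,y')$ of a product of $2k-2$ shifted dominated functions. These shifts, together with $0$, have spread pairwise differences. Lemma \ref{lem:cs} gives $\int_G(\nu-1)DD'=o(1)$. Therefore
\[\Big|\int_Gg\Phi\Big|^2\leq B^2\int_G\nu\int_G\nu\Phi^2=B^2\int_G\Phi^2+o(1),\]
and in the last integral each $D_l$ may be replaced by $D_l^\flat$.
\end{proofof}

\section{Comparing different directions}\label{sec:bessel}

We begin with the Diophantine statement promised in Section \ref{sec:toy}.

\begin{lemma}\label{lem:dio}
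Let $\cS\subseteq\TT$ have $d+1$ elements. Suppose that $\xi\in K$ and $\lambda_\tau\in\OO$ satisfy
\[|\xi-\lambda_\tau|_v\leq W^{O(1)}N^{-d+n\sigma_v(\tau)/n_v}\qquad\text{for all $\tau\in\cS$ and all $v$.}\]
Then the $\lambda_\tau$ are all equal.
\end{lemma}

\begin{proof}
Let $V\subseteq K^\cS$ be a fixed subspace of least dimension that contains $\mathbf 1=(1,\dots,1)$ and contains $\lambda=(\lambda_\tau)$ for a set of $N$ in the ultrafilter. Write $\dim V=a+1$, and suppose for a contradiction that $a\geq1$.

Fix $v$. Choose a basis of $V^*$ from among the coordinate functions $u_\tau$, greedily in increasing order of $\sigma_v(\tau)$. Let $m_v$ be the sum of $\sigma_v(\tau)$ over this basis. The number of basis elements with $\sigma_v(\tau)\geq c$ is the dimension of
\[V_{v,c}=\{u\in V:u_\tau=0\text{ whenever }\sigma_v(\tau)<c\}.\]
Hence $m_v=\sum_{c=1}^{d-1}\dim V_{v,c}$.

\begin{claim}\label{claim:weight}
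We have $\sum_vm_v\leq da-1$.
\end{claim}

\begin{proofof}{of Claim \ref{claim:weight}}
Let $\cS_g$ be the set of directions $(g,j)$ in $\cS$, and put $s_g=|\cS_g|$. Let $V_g$ be the space of vectors in $V$ supported on $\cS_g$, and put $r_g=\dim V_g$. For $1\leq c\leq d-1$, let $V_g^{\geq c}$ and $V_g^{<c}$ consist of the vectors in $V_g$ supported on $j\geq c$ and on $j<c$. These are the spaces $V_{v_g,c}$ and $V_{v_g',d-c}$. So
\begin{equation}\label{eq:cuts}
m_{v_g}+m_{v_g'}=\sum_{c=1}^{d-1}\big(\dim V_g^{\geq c}+\dim V_g^{<c}\big).
\end{equation}
Each summand is at most $r_g$. We say that $V_g$ \emph{splits at $c$} if equality holds. A place outside the pairs has $m_v=0$. If $\sum_gr_g\leq a$, then $\sum_vm_v\leq(d-1)a\leq da-1$, as required.

Otherwise $V=\bigoplus_gV_g$, and so $V_g$ contains the indicator vector of $\cS_g$. If $s_g\geq1$, choose $s_g-1$ values of $c$, one separating each two consecutive elements of $\cS_g$. If $V_g$ splits at $e$ of them, then it contains the indicator vectors of the $e+1$ resulting blocks, so $e\leq r_g-1$. Thus at least $s_g-r_g$ summands in \eqref{eq:cuts} are at most $r_g-1$. This gives $m_{v_g}+m_{v_g'}\leq dr_g-s_g$, which is also true when $s_g=0$. Summing over $g$, we get $\sum_vm_v\leq d(a+1)-(d+1)=da-1$.
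\end{proofof}

Let $u_{\tau_0}$ be the first element of the basis chosen at $v$. As $u_\tau$ runs over the other elements, the differences $u_\tau-u_{\tau_0}$ are independent linear forms $\ell_{v,1},\dots,\ell_{v,a}$ on $V/K\mathbf 1$. Since $\sigma_v(\tau_0)\leq\sigma_v(\tau)$, the hypothesis gives
\[|\lambda_\tau-\lambda_{\tau_0}|_v^{n_v}\leq W^{O(1)}N^{-dn_v+n\sigma_v(\tau)}.\]
By Claim \ref{claim:weight},
\[\prod_v\prod_{j=1}^a|\ell_{v,j}(\lambda)|_v^{n_v}\leq W^{O(1)}N^{n(\sum_vm_v-da)}\leq N^{-1}.\]
Identify $V/K\mathbf 1$ with $K^a$ by means of the forms at one place. Then $\lambda$ becomes a non-zero point of $\OO^a$ of size $N^{O(1)}$. By Theorem \ref{thm:subspace} it lies in one of finitely many fixed proper subspaces. One of these works for a set of $N$ in the ultrafilter, contradicting the minimality of $V$.
\end{proof}

\begin{lemma}\label{lem:fill}
If $|\cS|=d+1$, then $Z_\cS\subseteq Z_0$.
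\end{lemma}

\begin{proof}
Let $Q=\sum_{\tau\in\cS}q_\tau z_\tau^{d-1}[N/H_\tau]$ belong to $\cQ_\cS$. We first find $Q_0\in\cQ_0$ such that
\begin{equation}\label{eq:fourier}
|\widehat Q(\xi)|^2\leq|\widehat{Q_0}(\xi)|^2+o(1)\qquad\text{uniformly in }\xi.
\end{equation}
Let $\OO^*$ be the dual lattice of $\OO$ under the trace form. Choose a moderate positive integer $q$ with $qq_\tau^{-1}\OO^*\subseteq\OO$ for all $\tau\in\cS$.

Suppose that $|\widehat Q(\xi)|\geq1/W$. The number $\widehat Q(\xi)$ is a product of Dirichlet kernels, so each $q_\tau z_\tau^{d-1}\xi$ lies within distance $W^{O(1)}/N$ of $\OO^*$. Multiply by $q/(q_\tau z_\tau^{d-1})$ and use \eqref{eq:units}. As $z_\tau$ is a unit, we obtain $\lambda_\tau\in\OO$ with
\[|q\xi-\lambda_\tau|_v\leq W^CN^{-d+n\sigma_v(\tau)/n_v},\]
where $C$ is fixed and independent of $\xi$. Lemma \ref{lem:dio} applies to any choice of such a $\xi$ for each $N$. So the $\lambda_\tau$ have a common value $\lambda$.

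Since $|\cS|>d$, the set $\cS$ involves at least two pairs of places. So for every $v$ some $\tau\in\cS$ has $\sigma_v(\tau)=0$, and hence $|q\xi-\lambda|_v\leq W^CN^{-d}$ for every $v$. Take $Q_0=q[N^d/W^{C'}]$ with $C'$ fixed and large. Then $Q_0\in\cQ_0$, and $\widehat{Q_0}(\xi)=1+o(1)$ for all the $\xi$ under consideration. This proves \eqref{eq:fourier}.

Now let $g$ be bounded and let $\vQ=(Q_1,\dots,Q_s)$ be a list from $\cQ_\cS$. We have
\[\|g\|_{\vQ}^{2^s}=\E_{h_2,\dots,h_s}\sum_\xi|\widehat{Q_1}(\xi)|^2\,\big|\widehat{g_h}(\xi)\big|^2,\qquad g_h(x)=\prod_{\omega\in\{0,1\}^{s-1}}g\big(x+\omega\cdot(h_2,\dots,h_s)\big).\]
By \eqref{eq:fourier} and Parseval's identity, replacing $Q_1$ with a suitable member of $\cQ_0$ decreases this by at most $o(1)$. We do the same for each entry in turn. By \eqref{eq:char}, every bounded $g$ orthogonal to $Z_0$ is orthogonal to $Z_\cS$. Such $g$ are dense in $Z_0^\perp$, and the lemma follows.
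\end{proof}

\begin{lemma}\label{lem:commute}
If $\cS,\cS'\subseteq\TT$ are disjoint and non-empty, then $\Pi_\cS$ and $\Pi_{\cS'}$ commute, and $Z_\cS\cap Z_{\cS'}\subseteq Z_{\cS\cup\cS'}$.
\end{lemma}

\begin{proof}
Put $Y=Z_\cS\cap Z_{\cS'}\cap Z_{\cS\cup\cS'}$. The projection $\Pi_Y$ onto $Y$ is again a conditional expectation. Let $\vQ$ be a list from $\cQ_\cS$. We claim that
\begin{equation}\label{eq:dualin}
\cD_{\vQ}g\in Y\qquad\text{for every bounded }g\in Z_{\cS'}.
\end{equation}
The operator $\cD_{\vQ}$ is multilinear, and it is $L^2$-continuous on uniformly bounded inputs. So it suffices to show that $f=\cD_{\vQ}(g_\omega)$ lies in $Y$ when each $g_\omega$ is a dual for some list from $\cQ_{\cS'}$.

Such an $f$ is a $\vQ$-dual. It is also an average of products of translates of the $g_\omega$, so it is a $\vQ'$-dual for a list $\vQ'$ from $\cQ_{\cS'}$. Hence $f\in Z_\cS\cap Z_{\cS'}$. A progression $Q$ of bounded rank differs from $Q+\eps Q$ by $O(\eps)$ in total variation. Using this one entry at a time, we get
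\[\|g'\|_{\vQ}^{2^s}\leq\|g'\|_{\eps\vQ}^{2^s}+O(\eps)\qquad\text{for }|g'|\leq1,\]
and similarly for $\vQ'$. With \eqref{eq:gcs}, this verifies the hypothesis of Theorem \ref{thm:concat} for $f$, with $c_1$ independent of $N$. For fixed $\eps\leq1$, the list $\eps(\vQ+\vQ')$ comes from $\cQ_{\cS\cup\cS'}$. By \eqref{eq:char}, $f$ is therefore orthogonal to every bounded function in $Z_{\cS\cup\cS'}^\perp$. So $f\in Z_{\cS\cup\cS'}$, and \eqref{eq:dualin} holds.

Now let $g\in Z_{\cS'}$ be bounded, and put $g'=g-\Pi_Yg$. This function is bounded, lies in $Z_{\cS'}$, and is orthogonal to $Y$. By \eqref{eq:dualin},
\[\lim\|g'\|_{\vQ}^{2^s}=\langle g',\cD_{\vQ}g'\rangle=0\]
for every list $\vQ$ from $\cQ_\cS$. So $g'\perp Z_\cS$, which says that $\Pi_\cS g=\Pi_Yg$. It follows that $\Pi_\cS\Pi_{\cS'}=\Pi_Y$. This operator is self-adjoint, so the two projections commute. Its range is $Z_\cS\cap Z_{\cS'}$, which therefore equals $Y$.
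\end{proof}

\begin{proofof}{of Proposition \ref{prop:bessel}}
By Lemma \ref{lem:commute} the projections $\Pi_\tau$ commute, and $\bigcap_{\tau\in\cS}Z_\tau\subseteq Z_\cS$ for every non-empty $\cS$. Decompose $L^2$ into the joint eigenspaces of the $\Pi_\tau$. By Lemma \ref{lem:fill}, an eigenspace on which at least $d+1$ of them act as the identity lies in $Z_0$. The function $\varphi$ has no component in such an eigenspace. Hence $\sum_\tau\|\Pi_\tau\varphi\|^2\leq d\|\varphi\|^2$, and we divide by $|\TT|=d\rho$.
\end{proofof}

\section{The PET induction}\label{sec:pet}

Here we prove Proposition \ref{prop:local}. Fix $\tau$ and write $z=z_\tau$. Thanks to Proposition \ref{prop:transfer}, we need Bergelson's PET induction \cite{pet} only for bounded functions.

The \emph{type} of a finite family of polynomials of degree at most $d$ is $(w_d,\dots,w_1)$, where $w_e$ is the number of distinct leading coefficients among its members of degree $e$. Types are well ordered lexicographically. Let $u_*$ be a non-constant member of least degree, and let $h\in\OO$. The \emph{derived family} consists of the polynomials
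\[u(m+h)-u_*(m)\quad\text{and}\quad u(m)-u_*(m),\]
as $u$ runs over the non-constant members. Its type is smaller: $w_e$ is unchanged for $e>\deg u_*$, and it drops by one for $e=\deg u_*$.

The first lemma removes the weight on the step. It is the argument of \cite[Lemma 3.5]{fhk}.

\begin{lemma}\label{lem:fhk}
For each $p$ there is an $s=s(p,d)$ with the following property. If $u_1,\dots,u_p\in\OO[y]$ have degree at most $d$, if $|g_l|\leq1$, and if $a$ is real and supported on $[M]$, then
\[\Big|M^{-n}\sum_ya(y)\int_G\prod_lg_l(x+u_l(y))\Big|\ll\|a\|_{U^s}.\]
The implied constant does not depend on the $u_l$.
\end{lemma}

\begin{proof}
We use induction on the type, for all $p$ at once. If all the $u_l$ are constant, take $s=1$. Otherwise, apply Cauchy--Schwarz in $x$ to remove the factors with $u_l$ constant, and subtract $u_*(y)$ from $x$. The square of the left side is then at most $M^{-n}\sum_{h\in[2M]}|V_h|$. Here $V_h$ is an expression of the same kind for the derived family, with weight $a_h(y)=a(y)a(y+h)$.

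Only finitely many types occur among families of at most $2p$ members, and $\|a\|_{U^s}\ll\|a\|_{U^{s+1}}$. So by induction there is a single $s$ with $V_h\ll\|a_h\|_{U^s}$ for all $h$. H\"older's inequality gives $M^{-n}\sum_h\|a_h\|_{U^s}\ll\|a\|_{U^{s+1}}^2$.
\end{proof}

\begin{lemma}\label{lem:pet}
Let $\mathcal M$ be a translate of $z^{-1}[M]$, and let $p\geq2$ be fixed. Let $u_1,\dots,u_p\in\OO[m]$ have degree at most $d$, moderate coefficients and non-constant pairwise differences. If $g_1,\dots,g_p$ are bounded and $g_1\perp Z_\tau$, then
\[\E_{m\in\mathcal M}\int_G\prod_lg_l\big(x+z^du_l(m)\big)=o(1).\]
\end{lemma}

\begin{proof}
Relabel the indices $l\geq2$ so that $\deg(u_1-u_l)$ is largest for $l=p$, and subtract $z^du_p(m)$ from $x$. Then $u_p=0$, and $u_1$ has the largest degree in the family. We use induction on the type among families with these two properties. The condition $g_1\perp Z_\tau$ is translation invariant by \eqref{eq:char}, so constant terms may be absorbed into the functions.

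Suppose first that $\deg u_1=1$. We may assume $u_l=c_lm$, with the $c_l$ distinct and moderate. At a cost of $o(1)$, replace $m$ by $m+z^{-1}(t_2+\dots+t_p)$ and average over $t_l\in[M/W]$. Then subtract $z^{d-1}\sum_{l\geq2}c_lt_l$ from $x$. For $l\geq2$, the factor $g_l$ no longer involves $t_l$. The factor $g_1$ is evaluated at
\[x+z^dc_1m+\sum_{l\geq2}(c_1-c_l)z^{d-1}t_l.\]
After Cauchy--Schwarz in each $t_l$, the average is $O(\|g_1\|_{\vQ})+o(1)$, where $\vQ$ is the list of progressions $(c_1-c_l)z^{d-1}[M/W]$. These belong to $\cQ_\tau$, so the average is $o(1)$.

Now suppose that $\deg u_1\geq2$. Choose $v_0$ with $\sigma_{v_0}(\tau)>0$, so that $e_{v_0}(\tau)<1$. Minkowski's theorem gives a non-zero moderate $h_0\in\OO$ with $|h_0|_v\leq W^{-3}$ for all $v\neq v_0$. By \eqref{eq:units} we have $zh_0\in[o(M)]$. So translation by $h_0$ changes $\mathcal M$ by a proportion $o(1)$.

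Among the non-constant members of least degree, choose $u_*$ so that its leading term differs from that of $u_1$, if this is possible. Remove $g_p$ by Cauchy--Schwarz, and apply van der Corput's inequality with the shifts $h_0,2h_0,\dots,H_0h_0$, where $H_0$ is fixed but arbitrarily large. It then suffices to show that, for all but finitely many fixed integers $j$, the average for the derived family with $h=jh_0$ is $o(1)$.

For all but finitely many $j$, two members of the derived family differ by a constant only if they are the two copies of a linear $u_l$. We merge each such pair by multiplying the two functions. The member $u_1(m+h)-u_*(m)$ is not merged, so it still carries $g_1$. We check that it has the largest degree. If $u_*$ and $u_1$ have different leading terms, its degree is $\deg u_1$. Otherwise all the non-constant $u_l$ have the same leading term. In that case every member of the derived family has degree at most $\deg u_1-1$, and $u_1(m+h)-u_*(m)$ has exactly this degree for all but one $h$.

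The derived family also contains $0$ and has moderate coefficients. So the induction hypothesis applies.
\end{proof}

\begin{proofof}{of Proposition \ref{prop:local}}
Let $g_i$ be bounded by $1$ and orthogonal to $Z_\tau$. We must show that $T_\tau(g_1,\dots,g_k)=o(1)$ whenever the other $g_j$ are dominated. Following the densification method of \cite{cfz}, we use induction on the number of $g_j$ that are not bounded.

Suppose that all of them are bounded. By Lemma \ref{lem:fhk} and Proposition \ref{prop:global}, we may take $y$ uniform on $[M]$. Substitute $y=zm+(z-1)y_0/W^2$. Then $m$ runs over a translate of $z^{-1}[M]$, and
\[R_j^\tau(y)=z^du_j(m)+\text{constant},\qquad u_j(m)=\frac{P_j(y_0+W^2m)-P_j(y_0)}{a_jW}.\]
The $u_j$ have moderate coefficients in $\OO$, and their differences are non-constant by non-degeneracy. So Lemma \ref{lem:pet} applies.

Now suppose that some $g_j$ is not bounded. Let $D'$ be the $(j,\tau)$-adjoint formed from the other functions. By Proposition \ref{prop:transfer},
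\[\lim|T_\tau(g_1,\dots,g_k)|^2\leq B^2\|(D')^\flat\|^2=B^2\lim\int_G(D')^\flat D'.\]
Up to the factor $B^{k-1}$, the last integral is $T_\tau$ with $g_j$ replaced by $B^{1-k}(D')^\flat$, a function bounded by $1$. It is $o(1)$ by the induction hypothesis.
\end{proofof}

\section{Concluding remarks}\label{sec:remarks}

Theorem \ref{thm:main} has a consequence for rational primes. Prime elements of residue degree greater than $1$ make a negligible contribution to $S(z;N,A)$. Write $x$ and $y$ in coordinates. The norms $\Nm_{K/\Q}F_i(x,y)$ are then $k$ integer polynomials in $2n$ variables, and their absolute values are simultaneously prime infinitely often. Their degrees may be arbitrarily large while the number of variables stays fixed.

Two limitations of the argument should be noted. The first is that Proposition \ref{prop:bessel} allows local structure in a proportion $1/\rho$ of the directions. To obtain an asymptotic formula in a fixed field, one would have to exclude this structure too, and that is again a problem about primes in short regions. Over $\Q$ there is only one infinite place, so there is nothing to average over. The second is that non-degeneracy is needed in Lemmas \ref{lem:spread} and \ref{lem:pet}. We therefore say nothing about two polynomials that differ by a constant.

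The size of $n_0(k)$ comes mainly from the number of factors in Lemma \ref{lem:cs} and from the square roots in the induction on $I$. We have not tried to optimize either.

\section*{Appendix: The sieve estimates}

The computation for $\theta$ follows the Goldston--Y{\i}ld{\i}r{\i}m argument, in the form given in \cite[Section 10]{tz1} and in the appendix of \cite{lw}. See \cite{kmmsy} for number fields. We include it because it matters here that $\log R/\log|G|$ can be taken independent of $K$.

\begin{proofof}{of Proposition \ref{prop:corr}}
Put $\alpha_l(x)=c_lWx+\gamma_l$ and $\Delta=\prod_{l<l'}(c_{l'}\gamma_l-c_l\gamma_{l'})$. The event $\Delta=0$ has probability $O(N^{-1/2})$. The weights are at most $N^{o(1)}$ by the divisor bound, so we may discard this event. Fix the random data with $\Delta\neq0$. We shall show that, uniformly,
\begin{equation}\label{eq:fixed}
X^{-n}\sum_{x\in\Omega}\Big(\prod_l\theta(\alpha_l(x))-1\Big)\ll\mathcal E+o(1),\qquad\mathcal E=\prod_{\pp\mid\Delta,\ \pp\nmid W}\Big(1+\frac C{\Nm\pp}\Big)-1,
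\end{equation}
for a fixed constant $C$.

An ideal $\ia$ has a fundamental domain of diameter $O(\Nm\ia^{1/n})$. So if $\Nm\ia\leq X^{n/2}$, each coset of $\ia$ meets $\Omega$ in
\begin{equation}\label{eq:lattice}
\big(|\Omega|+O(X^{n-1/2})\big)/\Nm\ia
\end{equation}
points. Expand each $\theta(\alpha_l(x))$ as a sum over squarefree ideals $\ia_l,\ia_l'$ of norm at most $R$. No prime dividing $W$ divides $\alpha_l(x)$, and $c_lW$ is invertible modulo every other prime. So the set of $x$ for which $\ia_l$ and $\ia_l'$ divide $\alpha_l(x)$ for all $l$ is either empty or a coset of the least common multiple $\ia$ of these ideals. We have $\Nm\ia\leq R^{2J}=X^{n/2}$. The sum of $1/\Nm\ia$ over all choices is $\log^{O(1)}N$. By \eqref{eq:lattice} we may therefore replace each count by $|\Omega|$ times the density of the corresponding set in $\OO$, with total error $o(X^n)$.

Write $e^t\chi(t)=\int_\R\psi(\eta)e^{-it\eta}d\eta$, where $\psi$ is rapidly decreasing. Put $s_l=(1+i\eta_l)/\log R$ and $s_l'=(1+i\eta_l')/\log R$. By the Chinese remainder theorem, the coefficient of $|\Omega|$ is
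\[\left(\frac{\phi(W)}{W^n}\kappa\log R\right)^j\int_{\R^{2j}}\prod_\pp E_\pp\ \prod_l\psi(\eta_l)\psi(\eta_l')\,d\eta_l\,d\eta_l'.\]
Here $E_\pp=1$ if $\pp\mid W$, and $E_\pp=1+O(\Nm\pp^{-1-1/\log R})$ always. If $\pp\nmid W\Delta$, then $\pp$ cannot divide two of the $\alpha_l(x)$, so
\[E_\pp=1-\sum_l\big(\Nm\pp^{-1-s_l}+\Nm\pp^{-1-s_l'}-\Nm\pp^{-1-s_l-s_l'}\big).\]
The Euler product is $O(\log^{O(1)}R)$, so we may restrict the integral to $|\eta_l|,|\eta_l'|\leq\log^{1/2}R$. Compare $E_\pp$ with
\[E_\pp'=\prod_l\frac{(1-\Nm\pp^{-1-s_l})(1-\Nm\pp^{-1-s_l'})}{1-\Nm\pp^{-1-s_l-s_l'}}.\]
The product of the ratios $E_\pp/E_\pp'$ has three parts.
\begin{itemize}
\item The primes dividing $W$ give $(1+o(1))(W^n/\phi(W))^j$.
\item The primes not dividing $W\Delta$ give $1+o(1)$, as each ratio is $1+O(\Nm\pp^{-2})$.
\item The remaining primes give $1+O(\mathcal E)$.
\end{itemize}
From the pole of $\zeta_K$ we have
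\[\prod_\pp E_\pp'=(1+o(1))\prod_l\frac{s_ls_l'}{\kappa(s_l+s_l')}.\]
Finally,
\[\iint\frac{(1+i\eta)(1+i\eta')}{2+i\eta+i\eta'}\psi(\eta)\psi(\eta')\,d\eta\,d\eta'=\int_0^\infty\chi'(t)^2dt=1.\]
Together these estimates prove \eqref{eq:fixed}.

For $\theta^\sharp$ we sift by prime ideals of norm $N^{o(1)}$. By \eqref{eq:lattice} and the fundamental lemma of the sieve,
\[\sum_{x\in\Omega}\prod_l\theta^\sharp(\alpha_l(x))=(1+o(1))|\Omega|\prod_{\pp\mid\mathcal P,\ \pp\nmid W}\Big(1-\frac{j_\pp}{\Nm\pp}\Big)\Big(1-\frac1{\Nm\pp}\Big)^{-j}+o(X^n).\]
Here $j_\pp\leq j$ is the number of roots of $\prod_l\alpha_l$ modulo $\pp$, and $j_\pp=j$ unless $\pp\mid\Delta$. So \eqref{eq:fixed} holds for $\theta^\sharp$ as well.

It remains to show that $\mathcal E$ has expectation $o(1)$. Let $q$ be the product of the moderate elements from Definition \ref{def:spread}, taken over the factors of $\Delta$. Since $\log\Nm q\ll w$, there are $O(w/\log w)$ primes $\pp\nmid W$ dividing $q$. They contribute a factor $1+o(1)$ to $1+\mathcal E$. So do the $O(\log N/\log\log N)$ primes dividing $\Delta$ that have norm greater than $\log N$. Each other prime $\pp\nmid W$ divides $\Delta$ with probability $O(1/\Nm\pp)$. Expand the product over these primes, and group its terms according to a prime factor of largest norm. We obtain
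\[\E\,\mathcal E\ll o(1)+\sum_{\pp\nmid W}\frac1{\Nm\pp^2}\prod_{\Nm\pp'\leq\Nm\pp}\Big(1+\frac C{\Nm\pp'}\Big)\ll o(1)+\sum_{\Nm\pp>w}\frac{\log^C\Nm\pp}{\Nm\pp^2}=o(1).\]
\end{proofof}

\begin{proofof}{of Proposition \ref{prop:global}}
By monotonicity of the norms we may assume that $s\geq2$. Put $\Lambda_i^\sharp(x)=\theta^\sharp(a_iWx+b_i)$. We treat $\Lambda_i-\Lambda_i^\sharp$ and $\Lambda_i^\sharp-1$ separately.

The indicator function of $a_iW[L]+b_i$ is an integral of characters of $\OO$ against a measure of total variation $O(\log^nN)$. Multiplication by a character preserves $U^s$ norms. So Theorem \ref{thm:kai} gives
\[\|\Lambda_i-\Lambda_i^\sharp\|_{U^s([L])}\ll\log^{-C}N\]
for every fixed $C$. The same bound holds for the norm $U^s(G)$. Indeed, the sum over cubes in $G$ is a sum of $O(1)$ Gowers inner products on $\OO$ of translates of $(\Lambda_i-\Lambda_i^\sharp)1_{[L]}$.

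Each $Q\in\cQ_0$ has density at most $W^{O(1)}$ with respect to the uniform measure on $G$, and so does $Q-Q$. For $s\geq2$, the quantity $\|g\|_{\vQ}^{2^s}$ is an average of non-negative terms over $h_1\in Q_1-Q_1$, and likewise for each other entry. Hence $\|g\|_{\vQ}\leq W^{O(1)}\|g\|_{U^s(G)}$ for every $g$. It follows that $\|\Lambda_i-\Lambda_i^\sharp\|_{\vQ}=o(1)$.

If the $h_j\in Q_j-Q_j$ are independent and uniform, the vertices $\omega\cdot h$ lie in $[O(L)]$ and have spread pairwise differences. The proof of \eqref{eq:forms} applies to $\Lambda_i^\sharp$ with any fixed number of factors. Expanding the box norm then gives $\|\Lambda_i^\sharp-1\|_{\vQ}=o(1)$. This proves the first assertion.

The second assertion is trivial if $\iota=0$. If $\iota=1$, put $\varpi^\sharp(y)=\theta^\sharp(W^2y+y_0)$. As above, Theorem \ref{thm:kai} gives $\|(\varpi-\varpi^\sharp)1_{[M]}\|_{U^s}=o(1)$. To see that $\|(\varpi^\sharp-1)1_{[M]}\|_{U^s}=o(1)$, take $h$ uniform in $[2M]^s$ and expand the product over $\omega$. Then apply Proposition \ref{prop:corr} to each term, with $X=M$ and $\Omega=\bigcap_\omega([M]-\omega\cdot h)$. The main terms cancel.
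\end{proofof}

\end{document}
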